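\documentclass[10pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\newcommand{\head}[1]{\subsubsection*{\normalfont\textbf{#1}}}

\begin{document}
\title[The Kaplan--Yorke conjecture for solenoidal attractors]{On the Kaplan--Yorke conjecture and absolute continuity for solenoidal attractors}
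\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kaplan--Yorke conjecture for the skew products $(x,y)\mapsto (Tx,Ay+\phi(x))$, where $T$ is any expanding map of a compact manifold and $A$ is any invertible linear contraction of $\R^d$. The dimension formula holds for every $C^1$ forcing term $\phi$ satisfying an explicit non-degeneracy condition, which over the circle only excludes coboundaries. We also find the dimension of the attractor and of each of its stable slices. When $Tx=bx$ on the circle, $\phi$ is $C^2$ and $b|\det A|>1$, we show that the physical measure is absolutely continuous exactly when $\phi$ is non-degenerate. This removes the genericity assumption from Tsujii's theorem on fat solenoids and extends it to fibres of all dimensions. The proofs adapt the variance summation method of Kittle and Kogler.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
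\tableofcontents

\section{Introduction}

Two basic questions about a chaotic attractor are what the dimension of its physical measure is and whether this measure has a density. Kaplan and Yorke (\cite{KY79}, \cite{FKYY83}) conjectured that the dimension can typically be read off from the Lyapunov exponents. Their formula is an upper bound by Ledrappier \cite{Led81}, and it is known for surface diffeomorphisms \cite{You82} and for sufficiently random compositions of diffeomorphisms \cite{LY88}. The difficult systems are the deterministic ones with overlaps or with several rates of contraction. The standard test cases, which go back to \cite{KY79}, are skew products that contract linearly over an expanding base. For one-dimensional fibres over $x\mapsto bx$, Tsujii \cite{Tsu01} proved absolute continuity in the area expanding case for generic forcing terms, and Ren \cite{Ren24a} proved the dimension formula for analytic forcing terms that are not coboundaries.

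In this paper we settle the conjecture for such skew products, with an arbitrary expanding base and an arbitrary linear contraction in any dimension. We also determine the exceptions in Tsujii's theorem. As an example, consider on $\R/\Z\times\R^2$ the map
\begin{equation}\label{eq:SW}
(x,y_1,y_2)\mapsto (2x,\ \lambda_1y_1+\cos 2\pi x,\ \lambda_2y_2+\sin 2\pi x).
\end{equation}
Our results show that the Kaplan--Yorke formula holds for all $\lambda_1,\lambda_2\in(0,1)$, and that the physical measure is absolutely continuous whenever $\lambda_1\lambda_2>1/2$.

Let $M$ be a compact connected Riemannian manifold without boundary. Let $T:M\to M$ be a $C^2$ expanding map, so that $\|(DT)^{-1}\|\le\theta<1$, and write $\deg T$ for the number of preimages of a point. Let $A\in \mathrm{GL}_d(\R)$ have spectral radius less than one and let $\phi:M\to\R^d$ be $C^1$. We study
\[
F:M\times\R^d\to M\times \R^d,\qquad F(x,y)=(Tx,\,Ay+\phi(x)).
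\]
A \emph{history} of $x\in M$ is a sequence $\omega=(x_n)_{n\ge0}$ with $x_0=x$ and $Tx_{n+1}=x_n$. We set
\[
S(\omega)=\sum_{n\ge1}A^{n-1}\phi(x_n)\quad\text{and}\quad
DS(\omega)=\sum_{n\ge1}A^{n-1}D\phi(x_n)\,(DT^n(x_n))^{-1}.
\]
The points $(x_0,S(\omega))$ form the attractor $\Lambda$ of $F$. The linear map $DS(\omega):T_{x_0}M\to\R^d$ is the slope of the unstable manifold determined by $\omega$. We write $\Lambda_x=\{y:(x,y)\in\Lambda\}$ for the stable slices.

The map $T$ has a unique absolutely continuous invariant probability measure $\rho_0$. The physical (or SRB) measure $\mu$ is the unique $F$-invariant probability measure projecting to $\rho_0$. Its positive Lyapunov exponents add up to $h_0=\int\log|\det DT|\,d\rho_0$. Its negative exponents are $-\chi_1\ge\dots\ge-\chi_d$, where the $e^{-\chi_i}$ are the moduli of the eigenvalues of $A$. Put $\chi=\chi_1+\dots+\chi_d=-\log|\det A|$. For $h\ge\chi$ let $s_A(h)=d$, and for $0\le h<\chi$ let
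\begin{equation}\label{eq:sA}
s_A(h)=k+\frac{h-\chi_1-\dots-\chi_k}{\chi_{k+1}},
\end{equation}
where $k\geq 0$ is maximal with $\chi_1+\dots+\chi_k\le h$. The Kaplan--Yorke dimension of $\mu$ is then $\dim M+s_A(h_0)$. Recall that a measure $\lambda$ is exact dimensional with $\dim\lambda=s$ if $\log\lambda(B(z,r))/\log r\to s$ as $r\to 0$ for $\lambda$-almost every $z$. In our setting the conjecture reads as follows.

\begin{conjecture}[Kaplan--Yorke]\label{conj}
For a typical $\phi$ we have $\dim\mu=\dim M+s_A(h_0)$.
\end{conjecture}

Some forcing terms have to be excluded, as $\phi=0$ shows. By an \emph{eigencovector} we mean a non-zero $\R$-linear map $\ell:\R^d\to\C$ with $\ell A=\zeta\ell$ for some $\zeta\in\C$.

\begin{definition}\label{def:nondeg}
We call $\phi$ \textbf{non-degenerate} if for every eigencovector $\ell$, every $x\in M$ and every non-zero $u\in T_xM$, the number $\ell DS(\omega)u$ is not the same for all histories $\omega$ of $x$.
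\end{definition}

By Lemma~\ref{lem:generic}, this condition holds on an open and dense subset of $C^r(M,\R^d)$ for every $r\ge1$. Our first theorem therefore proves Conjecture~\ref{conj}, with an explicit meaning for the word ``typical''.

\begin{theorem}\label{thm:KY}
If $\phi$ is non-degenerate, then $\mu$ is exact dimensional and
\[
\dim\mu=\dim M+s_A(h_0).
\]
\end{theorem}

There is no assumption on how the unstable manifolds intersect each other, and $A$ may have complex or repeated eigenvalues and Jordan blocks. The same argument gives the dimension of the attractor. It confirms for these systems the conjecture of Hasselblatt--Schmeling \cite{HS04} that the dimension of a hyperbolic set is the sum of the dimensions of its stable and unstable slices.

\begin{theorem}\label{thm:attractor}
If $\phi$ is non-degenerate, then for every $x\in M$ the Hausdorff and box dimensions of $\Lambda_x$ equal $s_A(\log\deg T)$. Those of $\Lambda$ equal $\dim M+s_A(\log\deg T)$.
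\end{theorem}

We turn to absolute continuity.

\begin{theorem}\label{thm:AC}
Let $Tx=bx$ on $\R/\Z$ for an integer $b\ge2$, let $\phi$ be $C^2$ and suppose that $b|\det A|>1$. Then $\mu$ is absolutely continuous if and only if $\phi$ is non-degenerate.
\end{theorem}

\begin{remark}
If $b|\det A|<1$, then $\Lambda$ has zero volume. We do not decide absolute continuity when $b|\det A|=1$ or for other base maps. Nor do we treat non-linear fibre maps, so the Kaplan--Yorke conjecture for general smooth maps is not addressed. Some regularity of $\phi$ is needed: a step function gives a fat baker's map, for which the formula fails at reciprocals of Pisot numbers \cite{AY84}.
\end{remark}

The proofs rest on the variance summation method. It was initiated by Kittle \cite{Kit23} and developed by Kittle--Kogler \cite{KK24} to prove absolute continuity of self-similar measures. In this method an entropy gap is turned into conditional variance at a given scale, and many such contributions are added up until the measure is smooth at that scale. Three obstacles arise in our setting. The measures are not conformal, different parts of a history do not contribute independently to $S$, and no separation is assumed. Section~\ref{sec:outline} explains how we deal with them.

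\head{Expanding Maps of the Circle}
When $M=\R/\Z$, Lemma~\ref{lem:circle} shows that $\phi$ is degenerate if and only if
\begin{equation}\label{eq:cobound}
\ell\phi=f\circ T-\zeta f
\end{equation}
for an eigencovector $\ell$ with eigenvalue $\zeta$ and a continuous $f:M\to\C$. This leads to a formula without exceptions.

\begin{corollary}\label{cor:circle}
Let $M=\R/\Z$ and let $\phi$ be any $C^1$ function. Let $U\subset\R^d$ be the span of the sets $\Lambda_x-\Lambda_x$, $x\in M$. Then $AU=U$, and $\mu$ is exact dimensional with $\dim\mu=1+s_{A|_U}(h_0)$.
\end{corollary}

\head{Smale--Williams Solenoids and Linear Filters}
The following family contains \eqref{eq:SW}. It also describes the response of a stable linear filter to the signal $\cos(2\pi b^nx)$.

\begin{corollary}\label{cor:filter}
Let $Tx=bx$ on $\R/\Z$ and $\phi(x)=v_1\cos2\pi x+v_2\sin2\pi x$. Assume that no proper $A$-invariant subspace of $\R^d$ contains both $v_1$ and $v_2$. Then $\mu$ and $\Lambda$ have dimension $1+s_A(\log b)$, and $\mu$ is absolutely continuous if $b|\det A|>1$.
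\end{corollary}

\head{Discussion of other work}
To our knowledge the closest result to Theorem~\ref{thm:KY} is due to Ren, who treats $Tx=bx$ and analytic $\phi$ when $d=1$ \cite{Ren24a} and when $A$ is a planar similarity with irrational rotation \cite{Ren24b}. His proofs follow the entropy method of Hochman \cite{Hoc14}. Thin solenoids were studied by Bothe \cite{Bot95}, Simon \cite{Sim97} and in \cite{HS04}. Gr\"oger--Hunt \cite{GH13} verified the Kaplan--Yorke formula for prevalent couplings of skinny baker's maps. Tsujii's theorem rests on a transversality condition, which holds generically and has been checked for some explicit parameter ranges. Conditions of this type also give smooth densities \cite{AGT06} and higher dimensional examples \cite{BB18}.

There has been much recent progress on related dimension formulas. The exact overlaps conjecture on the line was proved in \cite{OAI26} and \cite{KK26}, and the second paper also uses variance summation. Li--Pan--Tong--Xu \cite{LPTX26} treat surface repellers and non-linear planar iterated function systems, and Li--Pan--Zhang \cite{LPZ26} treat self-affine measures in $\R^d$. The measures on our slices are not generated by an iterated function system on $\R^d$, since their translation parts depend on the base point.

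\section{Main Result and Outline}

\subsection{Main Result}\label{sec:main}
A \emph{weight} is a Lipschitz function $g:M\to(0,1)$ with $\sum_{Ty=x}g(y)=1$ for all $x$. It defines a Markov chain that moves from $x$ to a preimage $y$ with probability $g(y)$. Let $\PP_x$ be the resulting law on the histories of $x$, let $\rho$ be the stationary measure of the chain, and put
\[
\PP=\int\PP_x\,d\rho(x),\qquad h=-\int\log g\,d\rho.
\]
We write $\nu_x$ for the law of $S$ under $\PP_x$. Let $\cD_n$ be the partition of $\R^d$ into the parallelepipeds $A^n(k+[0,1)^d)$, $k\in\Z^d$, and let $H_n$ denote Shannon entropy with respect to $\cD_n$.

\begin{theorem}\label{thm:entropy}
Let $\phi$ be non-degenerate and let $g$ be a weight. Then, uniformly in $x\in M$,
\[
\lim_{n\to\infty}\frac1nH_n(\nu_x)=\min\{h,\chi\}.
\]
\end{theorem}

If $U$ is a proper $A$-invariant subspace and $\pi:\R^d\to\R^d/U$ is the projection, then the induced matrix and $\pi\phi$ define a \emph{quotient system}. Its eigencovectors pull back to eigencovectors of $A$, so it inherits non-degeneracy. Applying Theorem~\ref{thm:entropy} to quotient systems will give the next result.

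\begin{theorem}\label{thm:dim}
Let $\phi$ be non-degenerate and let $g$ be a weight. For every $x$, the measure $\nu_x$ is exact dimensional of dimension $s_A(h)$. For every probability measure $m$ on $M$ with bounded density, $\int\delta_x\times\nu_x\,dm(x)$ is exact dimensional of dimension $\dim M+s_A(h)$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:KY} and~\ref{thm:attractor}]
The density $f_0$ of $\rho_0$ is positive and Lipschitz. The weight $g=f_0/((f_0\circ T)|\det DT|)$ has $\rho=\rho_0$ and $h=h_0$, and $\mu=\int\delta_x\times\nu_x\,d\rho_0(x)$. This gives Theorem~\ref{thm:KY}. The weight $g=1/\deg T$ has $h=\log\deg T$. With this weight the lower bounds in Theorem~\ref{thm:attractor} follow from Theorem~\ref{thm:dim}, and the upper bounds from Lemma~\ref{lem:upper} with $h'=h$.
\end{proof}

\subsection{Outline}\label{sec:outline}
We sketch the proof of Theorem~\ref{thm:entropy}. Assuming that the entropy of $\nu_x$ grows at a rate less than $h$, we have to show that it grows at the rate $\chi$.

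\head{From Separation to an Entropy Gap}
Consider histories of $x$ that differ in their first $n$ steps and then follow the same inverse branches. The common tail is random, and non-degeneracy forces it to separate the values of $S$ at an exponential scale. As in \cite{Hoc14}, the entropy missing at scale $A^n$ must then appear between the scales $A^n$ and $A^{Kn}$, even when the tail is known.

\head{From Entropy to Variance}
It follows that at some scale $A^N$, with $N-n$ large, a definite proportion of the histories can be arranged in pairs with a common tail whose values of $A^{-N}S$ differ by a vector of size about one. Conditioning on the pair leaves a fair choice between two points. This is our form of the conversion of entropy into variance in \cite{KK24}. Extracting such a two-point part is a classical coupling device, see \cite{Min73}.

\head{Summing the Variance}
In \cite{KK24} smoothness is measured by the \emph{detail} of a measure, the $L^1$ norm of its convolution with a derivative of a Gaussian. There the contributions of different blocks are added by approximating a sample by a sum of conditionally independent variables. This is not available to us, so we add the contributions one at a time. We use the limiting detail
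\[
D(\psi)=\lim_{n\to\infty}\sup_x\|(A^{-n}\nu_x)*\psi\|_1
\]
for all test functions $\psi$ simultaneously. The pairs produce a vector $v\ne0$ such that $D(\psi)$ is unchanged when $\psi$ is convolved with $\beta_v=\frac12(\delta_0+\delta_v)$. Since $\psi$ is arbitrary, this can be repeated. The variance of $\beta_v^{*j}$ tends to infinity, and so $\nu_x$ is asymptotically smooth in the direction $v$.

\head{Conclusion of Proof}
The smooth directions form an $A$-invariant subspace, which plays the role of the saturated subspace in \cite{Hoc17}. The quotient by it has no smooth direction, and hence must be trivial. This proves Theorem~\ref{thm:entropy}.

For Theorem~\ref{thm:AC} we look, as in \cite{Tsu01}, at the slopes of the unstable curves. They form a more strongly contracted solenoid, and Theorem~\ref{thm:entropy} implies that each eigencomponent of the slope determines the history. If $b|\det A|>1$, the position does not. We deduce that the unstable directions through a typical point span the whole space, and conclude with a theorem of De Philippis--Rindler \cite{DPR16}.

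\subsection{Notation}
Both $X\ll Y$ and $X=O(Y)$ mean $|X|\le CY$, where $C$ may depend on $T,g,A,\phi$ and on a fixed eigencovector, but on nothing else. Translation by $v$ is denoted $\tau_v$. The push-forward of a measure $\lambda$ by a linear map $B$ is $B\lambda$, and that of a density $\psi$ is $B_*\psi$. The shift on histories is $\sigma(x_n)_{n\ge0}=(x_{n+1})_{n\ge0}$. Entropies of random variables refer to $\PP$, and $\cD_n(Y)$ is the cell containing $Y$. We write $H_{m|n}$ for the conditional entropy of $\cD_m$ given $\cD_n$, and
\[
\underline h=\liminf_{n\to\infty}\frac1nH_n(S\mid x_0).
\]

\subsection{Organisation}
Section~\ref{sec:prelim} collects facts on histories and entropy, and section~\ref{sec:detail} studies $D$. The entropy gap and the pairs are obtained in section~\ref{sec:gap}, and Theorem~\ref{thm:entropy} is proved in section~\ref{sec:sum}. Theorem~\ref{thm:dim} is deduced in section~\ref{sec:dim}. Non-degeneracy is discussed in section~\ref{sec:nondeg}, absolute continuity in section~\ref{sec:AC} and the corollaries in section~\ref{sec:examples}.

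\section{Preliminaries}\label{sec:prelim}

\subsection{Histories}
We use the following standard facts about expanding maps, see \cite[Chapters 11 and 12]{VO16}. Let $\Theta=\max\|DT\|$ and let $\delta_0>0$ be small.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If $\dist(x,x')\le\delta_0$, then for each history $\omega$ of $x$ there is a unique history $\omega'$ of $x'$ with $\dist(x_n,x_n')\le\delta_0$ for all $n$. We call it \emph{parallel} to $\omega$. The point $x'_n$ depends only on $x_n$ and $x'$, and
\[
\Theta^{-n}\dist(x,x')\le \dist(x_n,x_n')\le\theta^n\dist(x,x').
\]
Over a set of diameter at most $\delta_0$, being parallel is an equivalence relation. Distinct points of $T^{-n}x$ are at distance $\gg\Theta^{-n}$, and $\bigcup_nT^{-n}x$ is dense.
\item\label{H2} (Bounded distortion.) The map $\omega\mapsto\omega'$ sends $\PP_x$ to a measure with density $\exp(O(\dist(x,x')))$ with respect to $\PP_{x'}$.
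\item\label{H3} (Ruelle's theorem.) For continuous $f$ we have $\E_x[f(x_n)]\to\int f\,d\rho$ uniformly in $x$. The measure $\rho$ has full support, and $\sigma$ preserves $\PP$ and is mixing.
\end{enumerate}
The series for $S$ and $DS$ converge uniformly and $\phi$ is $C^1$. Hence, for parallel histories of $x$ and $x'=\exp_xu$,
\begin{equation}\label{eq:Lip}
|S(\omega')-S(\omega)|\ll|u|\quad\text{and}\quad S(\omega')-S(\omega)=DS(\omega)u+o(|u|),
\end{equation}
uniformly in $\omega$. Together with \ref{H2} this shows that $x\mapsto\nu_x$ is weakly continuous. Therefore $x\mapsto\nu_x*\psi$ is continuous in $L^1$ for each $\psi\in L^1(\R^d)$.

The partial sum $S_n=\sum_{j=1}^nA^{j-1}\phi(x_j)$ is a function of $x_n$, and $S=S_n+A^nS\circ\sigma^n$. By the Markov property,
\begin{equation}\label{eq:selfsim}
A^{-n-k}\nu_x=\E_x\big[\tau_{A^{-n-k}S_n}\,A^{-k}\nu_{x_n}\big].
\end{equation}
Moreover $H(x_n\mid x_0)=nh$.

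\subsection{Entropy}
The following properties are elementary, and they also hold conditionally.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} If $|A^{-n}(Y-Y')|\ll1$, or if $Y-Y'$ is constant, then $H_n(Y)=H_n(Y')+O(1)$.
\item\label{E2} For $L\ge0$, a cell of $\cD_{n+L}$ meets $O(1)$ cells of $\cD_n$, and a cell of $\cD_n$ meets $O(e^{L\chi})$ cells of $\cD_{n+L}$. Hence $H_{n+L|n}=H_{n+L}-H_n+O(1)$ and $H_{n+L|n}\le L\chi+O(1)$.
\item\label{E3} $H_{m|n}$ is concave in the measure. On a mixture of two measures it exceeds the average by at most $\log2$.
\item\label{E4} $H_m-H_n\le H_{m|n}\le H_{m|l}+H_{l|n}$.
\end{enumerate}
Let $\mathbf u_L$ be the uniform probability density on $A^L[0,1)^d$.

\begin{lemma}\label{lem:uniform}
Uniformly in $x$ we have $n\underline h-o(n)\le H_n(\nu_x)\le n\min\{h,\chi\}+o(n)$.
\end{lemma}

\begin{proof}
By \ref{E2}, $H_n(\nu_x)\le n\chi+O(1)$. By \ref{E1}, $H_n(\nu_x)$ is at most $O(1)$ plus the entropy of $x_n$ under $\PP_x$. The latter equals $-\sum_{j=1}^n\E_x[\log g(x_j)]$, which is $nh+o(n)$ by \ref{H3}.

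For the lower bound fix $L$. By \eqref{eq:selfsim} and \ref{E1}--\ref{E3},
\[
H_{n+L}(\nu_x)-H_n(\nu_x)\ge\E_x[H_L(\nu_{x_n})]-O(1).
\]
The function $y\mapsto H_L(\nu_y)$ is within $O(1)$ of the continuous function $y\mapsto H_L(\nu_y*\mathbf u_L)$. So by \ref{H3} the right hand side is at least $H_L(S\mid x_0)-O(1)$ once $n$ is large in terms of $L$. Sum over $n$ in an arithmetic progression of step $L$, and then let $L\to\infty$.
\end{proof}

\section{Limiting Detail}\label{sec:detail}

\subsection{Definitions}
For $\psi\in L^1(\R^d)$ let
\[
D_n(\psi)=\sup_{x\in M}\|(A^{-n}\nu_x)*\psi\|_1.
\]
This is a translation invariant seminorm bounded by $\|\psi\|_1$. By \eqref{eq:selfsim},
\begin{equation}\label{eq:subharm}
\|(A^{-n-k}\nu_x)*\psi\|_1\le\E_x\big[\|(A^{-k}\nu_{x_n})*\psi\|_1\big].
\end{equation}
So $D_n$ decreases to a translation invariant seminorm $D$. The convergence is uniform on compact subsets of $L^1$, because each $D_n$ is $1$-Lipschitz. A change of variables gives $D_{n+1}(\psi)=D_n(A_*\psi)$, whence $D(A_*\psi)=D(\psi)$. Letting $n\to\infty$ in \eqref{eq:subharm} and using \ref{H3}, we obtain for every $k$
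\begin{equation}\label{eq:supavg}
D(\psi)\le\int\|(A^{-k}\nu_x)*\psi\|_1\,d\rho(x).
\end{equation}

\subsection{Smooth Directions}
Define
\[
V=\{v\in\R^d: D(\tau_v\psi-\psi)=0\text{ for all }\psi\in L^1(\R^d)\}.
\]

\begin{lemma}\label{lem:V}
The set $V$ is a linear subspace with $AV=V$. If $V\ne\R^d$, then the set $\bar V$ defined in the same way for the quotient system on $\R^d/V$ is $\{0\}$. If $V=\R^d$, then $D(\psi)=0$ whenever $\int\psi=0$.
\end{lemma}

\begin{proof}
Clearly $V$ is a closed subgroup, and $AV=V$ because $D\circ A_*=D$. Its identity component $V^0$ is an $A$-invariant subspace that is open in $V$. If $v\in V$, then $A^nv\to0$, so $A^nv\in V^0$ for some $n$. Thus $v\in V^0$ and $V=V^0$.

Let $\kappa_R$ be the uniform probability measure on the ball of radius $R$ in $V$, with $\kappa_R=\delta_0$ if $V=\{0\}$. Averaging the definition of $V$ gives $D(\psi*\kappa_R-\psi)=0$. Let $\pi:\R^d\to\R^d/V$ be the projection. For $f\in L^1(\R^d)$ we have $\|f*\kappa_R\|_1\to\|\pi_*f\|_1$ as $R\to\infty$. Indeed, on almost every coset of $V$ the norm tends to the absolute value of the integral of $f$ over the coset, and dominated convergence applies. If $V=\R^d$ this gives $D(\psi)\le|\int\psi|$.

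Otherwise, apply \eqref{eq:supavg} to $\psi*\kappa_R$ and let first $R$ and then $k$ tend to infinity. We find $D(\psi)\le\bar D(\pi_*\psi)$, where $\bar D$ is the seminorm of the quotient system. So if $\pi v\in\bar V$, then $D(\tau_v\psi-\psi)=0$ for all $\psi$, and $\pi v=0$.
\end{proof}

\subsection{From Detail to Entropy}

\begin{lemma}\label{lem:full}
If $V=\R^d$, then $H_n(\nu_x)\ge n\chi-o(n)$ uniformly in $x$.
\end{lemma}

\begin{proof}
Fix $L$ and put $\lambda=A^{-n}\nu_x$. By \ref{E1} and \ref{E2},
\[
H_{n+L}(\nu_x)-H_n(\nu_x)=H_{L|0}(\lambda*\mathbf u_L)+O(1).
\]
By Lemma~\ref{lem:V}, $\|\lambda*\mathbf u_L-\lambda*\mathbf u_0\|_1\to0$ as $n\to\infty$, uniformly in $x$. Decompose both measures into their common part and a remainder. Then \ref{E2} and \ref{E3} show that $H_{L|0}(\lambda*\mathbf u_L)=H_{L|0}(\lambda*\mathbf u_0)+O(1)$ for large $n$. By concavity,
\[
H_{L|0}(\lambda*\mathbf u_0)\ge\inf_yH_{L|0}(\tau_y\mathbf u_0)\ge L\chi-d\log2.
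\]
Hence $H_{n+L}(\nu_x)-H_n(\nu_x)\ge L\chi-O(1)$ for large $n$. Sum as before and let $L\to\infty$.
\end{proof}

\section{Entropy Gap and Variance Growth}\label{sec:gap}

In this section $\phi$ is non-degenerate and $\ell$ is a fixed eigencovector with eigenvalue $\zeta$. Note that $0<|\zeta|<1$.

\subsection{Separation by the Tail}

\begin{lemma}\label{lem:anticonc}
There are $\delta_1\in(0,\delta_0]$ and $c>0$ with the following property. Suppose $0<\dist(x,x')\le\delta_1$, and let $\omega'$ denote the history of $x'$ parallel to $\omega$. Then for all $t\in\C$ and $\eps>0$,
\[
\PP_x\big[\,|\ell S(\omega')-\ell S(\omega)-t|\le\eps\dist(x,x')\,\big]\ll\eps^c.
\]
\end{lemma}

\begin{proof}
Write $\Delta_{x,x'}(\omega)=(\ell S(\omega')-\ell S(\omega))/\dist(x,x')$. The diameter of the set $\{\ell DS(\omega)u: x_0=x\}$ is a continuous positive function of the unit tangent vector $(x,u)$. By compactness and \eqref{eq:Lip}, there are $c_0,\delta_1>0$ such that $\Delta_{x,x'}$ takes two values at distance at least $c_0$ whenever $0<\dist(x,x')\le\delta_1$. For every $n$,
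\begin{equation}\label{eq:recursion}
\Delta_{x,x'}(\omega)=t_n+\zeta^n\,\frac{\dist(x_n,x_n')}{\dist(x,x')}\,\Delta_{x_n,x_n'}(\sigma^n\omega),
\end{equation}
where $t_n$ is determined by $x_n$. By \ref{H1}, the factor in front of $\Delta_{x_n,x_n'}$ has modulus between $(|\zeta|/\Theta)^n$ and $\theta^n$.

The functions $\Delta_{x,x'}$ are uniformly bounded. So we can fix $q$ such that $\Delta_{x,x'}$ varies by at most $c_0/4$ once $x_q$ is given. There are then two choices of $x_q$ for which the ranges of $\Delta_{x,x'}$ are at distance at least $c_0/2$. Any disc of radius $c_0/5$ misses one of these ranges, and each choice has probability at least $p=(\min g)^q$.

Apply this to $\Delta_{x_n,x_n'}$ in \eqref{eq:recursion} with $n=jq$. If $\eps\le\frac{c_0}5(|\zeta|/\Theta)^{jq}$, then given $x_{jq}$, the next $q$ steps rule out the event in the lemma with probability at least $p$. The event therefore has probability at most $(1-p)^J$, where $J$ is the number of $j\ge0$ satisfying this inequality. The claim follows.
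\end{proof}

\subsection{Entropy Gap}
Fix a finite Borel partition $\mathcal P$ of $M$ into sets of diameter at most $\delta_1$, and a point in each cell. Let $\sA_n$ be the $\sigma$-algebra generated by $x_0$, by the cell $P$ containing $x_n$, and by the history of the chosen point of $P$ that is parallel to $\sigma^n\omega$. An atom of $\sA_n$ is finite. It contains exactly one history through each point of $T^{-n}x_0\cap P$, and these histories are parallel from time $n$ on. By \ref{H2}, the conditional probability of the one through $y$ is at most a constant times $\PP_{x_0}[x_n=y\mid x_n\in P]$. Hence
\begin{equation}\label{eq:atoment}
H(x_n\mid\sA_n)\ge nh-O(1).
\end{equation}

\begin{proposition}\label{prop:gap}
Suppose that $\underline h<h$. Then there is $\alpha>0$ such that for every $L\ge1$ there are integers $n\geq 1$ and $N$, with $N-n$ arbitrarily large, satisfying
\[
H_{N+L|N}(S\mid\sA_n)\ge\alpha L.
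\]
\end{proposition}

\begin{proof}
Let $E$ be the union of the atoms of $\sA_n$ containing two histories whose values of $\ell S$ differ by at most $e^{-K_0n}$. To estimate $\PP[E]$, fix $x_0$, $P$ and distinct $y,y'\in T^{-n}x_0\cap P$. For the histories of the atom through $y$ and $y'$, the difference of the values of $\ell S$ is
\[
t+\zeta^n(\ell S(w')-\ell S(w)).
\]
Here $t$ depends only on $y,y'$, and $w,w'$ are parallel histories of $y,y'$. By \ref{H2}, the law of $w$ given $x_0$ and $P$ is bounded by a constant times $\PP_y$. Since $\dist(y,y')\gg\Theta^{-n}$, Lemma~\ref{lem:anticonc} and a union bound give
\[
\PP[E]\ll(\deg T)^{2n}\big(e^{-K_0n}(\Theta/|\zeta|)^n\big)^c.
\]
We fix $K_0$ so large that this tends to zero.

The cells of $\cD_m$ shrink exponentially. So there is $K\ge1$ such that, for large $n$ and all $m\ge Kn$, the cell $\cD_m(S)$ determines $x_n$ on each atom outside $E$. By \eqref{eq:atoment},
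\[
H_m(S\mid\sA_n)\ge H(x_n\mid\sA_n)-\PP[E]\,n\log\deg T\ge nh-o(n).
\]
Put $n'=n+\lceil\sqrt n\rceil$. By \ref{E2}, along a sequence of $n$ we have
\[
H_{n'}(S\mid\sA_n)\le H_{n'}(S\mid x_0)\le n\underline h+o(n).
\]
Take a large $n$ in this sequence, $J=\lfloor Kn/L\rfloor$ and $m=n'+JL\ge Kn$. By \ref{E4},
\[
\sum_{j=0}^{J-1}H_{n'+(j+1)L|n'+jL}(S\mid\sA_n)\ge\tfrac12(h-\underline h)n.
\]
One of the terms is at least $\alpha L$ with $\alpha=(h-\underline h)/(2K)$, and the corresponding $N=n'+jL$ satisfies $N-n\ge\sqrt n$.
\end{proof}

\subsection{From Entropy to Variance}

\begin{lemma}\label{lem:pairs}
For each $L\ge1$ there are $C_L>0$ and a compact set $\cK\subset\R^d\setminus\{0\}$ such that the following holds. For every probability measure $\lambda=\sum_ip_i\delta_{y_i}$ with finitely many terms there are numbers $q_{ij}=q_{ji}\ge0$, vanishing unless $y_j-y_i\in\cK$, with $\sum_jq_{ij}\le p_i$ and
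\[
H_{L|0}(\lambda)\le(d+1)\log2+C_L\sum_{i,j}q_{ij}.
\]
\end{lemma}

\begin{proof}
Choose $a\in(0,1)$ so small that a set of diameter at most $a$ meets at most $2^d$ cells of $\cD_L$. Let $\cK=\{v:a\le|v|\le\sqrt d\}$. Among the admissible $q_{ij}$ choose those maximising $\eta=\sum_{i,j}q_{ij}$, and put $p_i'=p_i-\sum_jq_{ij}$. By maximality, two points $y_i,y_j$ in one cell of $\cD_0$ with $p_i',p_j'>0$ are at distance less than $a$. So the normalisation of $\sum_ip_i'\delta_{y_i}$ has $H_{L|0}\le d\log2$. The rest of $\lambda$ has mass $\eta$, and the lemma follows from \ref{E2} and \ref{E3}.
\end{proof}

\section{Variance Summation}\label{sec:sum}

\subsection{A Single Contribution}
Recall that $\beta_v=\frac12(\delta_0+\delta_v)$. Translation invariance gives $D(\psi*\beta_v)\le D(\psi)$ for all $v$ and $\psi$.

\begin{proposition}\label{prop:step}
Suppose that $\phi$ is non-degenerate and $\underline h<h$. Then there is $v\ne0$ such that $D(\psi*\beta_v)=D(\psi)$ for all $\psi\in L^1(\R^d)$.
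\end{proposition}

\begin{proof}
Take $\alpha$ from Proposition~\ref{prop:gap} and fix $L$ with $\alpha L\ge(d+1)\log2+1$. Let $C_L$ and $\cK$ be given by Lemma~\ref{lem:pairs}, and suppose that no $v\in\cK$ has the required property. The function $v\mapsto D(\psi*\beta_v)$ is continuous for each $\psi$. By compactness there are $\psi_1,\dots,\psi_m$ and $\delta>0$ such that
\begin{equation}\label{eq:drop}
\sum_{r=1}^mD(\psi_r*\beta_v)\le\sum_{r=1}^mD(\psi_r)-\delta\quad\text{for all }v\in\cK.
\end{equation}
Let $\eps>0$. Choose $k$ such that $D_k\le D+\eps$ on all the functions $\psi_r$ and $\psi_r*\beta_v$ with $v\in\cK$. Then take $n$ and $N$ from Proposition~\ref{prop:gap}, with $N-n$ large in terms of all previous choices. Consider the $L^1$-valued random variables
\[
\Phi_r(\omega)=\tau_{A^{-N}S_{N-k}(\omega)}\big((A^{-k}\nu_{x_{N-k}})*\psi_r\big).
\]
They satisfy $\|\Phi_r\|_1\le D(\psi_r)+\eps$, and $\E_x[\Phi_r]=(A^{-N}\nu_x)*\psi_r$ by \eqref{eq:selfsim}.

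Let $\omega,\omega'$ lie in the same atom of $\sA_n$ and put $v=A^{-N}(S(\omega')-S(\omega))$. The histories $\sigma^{N-k}\omega$ and $\sigma^{N-k}\omega'$ are parallel and start at distance at most $\theta^{N-k-n}\delta_1$. By \eqref{eq:Lip}, the vector
\[
v-A^{-N}(S_{N-k}(\omega')-S_{N-k}(\omega))=A^{-k}\big(S(\sigma^{N-k}\omega')-S(\sigma^{N-k}\omega)\big)
\]
tends to zero uniformly as $N-n\to\infty$. The map $(y,x)\mapsto\tau_y((A^{-k}\nu_x)*\psi_r)$ is uniformly continuous into $L^1$. So for $N-n$ large we have $\|\Phi_r(\omega')-\tau_v\Phi_r(\omega)\|_1\le\eps$. If $v\in\cK$, it follows that
\begin{equation}\label{eq:pairbound}
\big\|\tfrac12(\Phi_r(\omega)+\Phi_r(\omega'))\big\|_1\le D_k(\psi_r*\beta_v)+\eps\le D(\psi_r*\beta_v)+2\eps.
\end{equation}

Now fix an atom $\{\omega^i\}$ with conditional probabilities $p_i$. Apply Lemma~\ref{lem:pairs} to $\lambda=\sum_ip_i\delta_{A^{-N}S(\omega^i)}$. With $p_i'=p_i-\sum_jq_{ij}$, the symmetry of $q_{ij}$ gives
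\[
\E[\Phi_r\mid\sA_n]=\sum_{i,j}q_{ij}\,\tfrac12(\Phi_r(\omega^i)+\Phi_r(\omega^j))+\sum_ip_i'\,\Phi_r(\omega^i).
\]
By \eqref{eq:drop} and \eqref{eq:pairbound}, on this atom
\[
\sum_r\|\E[\Phi_r\mid\sA_n]\|_1\le\sum_rD(\psi_r)+2m\eps-\frac{\delta}{C_L}\big(H_{L|0}(\lambda)-(d+1)\log2\big).
\]
The average of $H_{L|0}(\lambda)$ over the atoms is $H_{N+L|N}(S\mid\sA_n)\ge\alpha L$. As $x_0$ is $\sA_n$-measurable, \eqref{eq:supavg} and the triangle inequality yield
\[
\sum_rD(\psi_r)\le\sum_r\int\|(A^{-N}\nu_x)*\psi_r\|_1\,d\rho(x)\le\sum_rD(\psi_r)+2m\eps-\frac{\delta}{C_L}.
\]
Since $m$, $\delta$ and $C_L$ do not depend on $\eps$, this is a contradiction.
\end{proof}

\subsection{Adding the Contributions}

\begin{corollary}\label{cor:V}
If $\phi$ is non-degenerate and $\underline h<h$, then $V\ne\{0\}$.
\end{corollary}

\begin{proof}
Let $v$ be as in Proposition~\ref{prop:step} and let $\psi\in L^1(\R^d)$. Applying the proposition $j$ times and using that binomial coefficients are unimodal, we get
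\[
D(\tau_v\psi-\psi)=D\big((\tau_v\psi-\psi)*\beta_v^{*j}\big)\le\|\psi\|_1\,\|\tau_v\beta_v^{*j}-\beta_v^{*j}\|_{\mathrm{TV}}=2^{1-j}\binom{j}{\lfloor j/2\rfloor}\|\psi\|_1.
\]
The right hand side tends to zero, so $v\in V$.
\end{proof}

\subsection{Conclusion of Proof of Theorem~\ref{thm:entropy}}
If $\underline h\ge h$, the theorem follows from Lemma~\ref{lem:uniform}. Assume that $\underline h<h$ and suppose that $V\ne\R^d$. The quotient system on $\R^d/V$ is non-degenerate. The projection $\pi$ maps each cell of $\cD_n$ into a bounded number of cells of the corresponding partition of the quotient. Hence $H_n(\pi S\mid x_0)\le H_n(S\mid x_0)+O(1)$, and Corollary~\ref{cor:V} applies to the quotient system. It gives $\bar V\ne\{0\}$, contrary to Lemma~\ref{lem:V}. Thus $V=\R^d$, and the theorem follows from Lemma~\ref{lem:full} and the upper bound in Lemma~\ref{lem:uniform}. \qed

\section{From Entropy to Dimension}\label{sec:dim}

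In this section Theorem~\ref{thm:dim} is proved. We use two standard facts \cite[Chapter 10]{Fal97}. If a measure vanishes on all sets of Hausdorff dimension less than $s$, then its lower local dimension is at least $s$ almost everywhere. If a set has upper box dimension at most $s$, then the upper local dimension is at most $s$ at almost every point of the set.

\subsection{Upper Bound}

\begin{lemma}\label{lem:upper}
Let $h'>0$ and $n_0\ge1$. Let $G$ be the set of histories satisfying $g(x_1)\cdots g(x_n)\ge e^{-nh'}$ for all $n\ge n_0$. Then $\{(x_0,S(\omega)):\omega\in G\}$ has upper box dimension at most $\dim M+s_A(h')$, and each of its slices has upper box dimension at most $s_A(h')$.
\end{lemma}

\begin{proof}
We may assume $h'<\chi$. Take $k$ as in \eqref{eq:sA} for $h'$, and put $r=e^{-n\chi_{k+1}}$. Restrict $x_0$ to a set of diameter at most $\delta_0$. By \ref{H2}, the first $n$ steps of the histories in $G$ follow $O(e^{nh'})$ inverse branches of $T^n$. Along each branch $S_n$ is an $O(1)$-Lipschitz function of $x_0$, and $S-S_n$ lies in the image under $A^n$ of a fixed ball. The singular values of $A^n$ are $e^{-n\chi_i+o(n)}$, so this image is covered by $e^{o(n)}\prod_{i\le k}(e^{-n\chi_i}/r)$ balls of radius $r$. Over each $r$-ball of $M$ we therefore need at most
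\[
e^{nh'+o(n)}\prod_{i\le k}\frac{e^{-n\chi_i}}{r}=r^{-s_A(h')-o(1)}
\]
balls of radius $O(r)$. Both claims follow.
\end{proof}

By the ergodic theorem, $-\frac1n\sum_{j\le n}\log g(x_j)\to h$ holds $\PP_x$-almost surely for $\rho$-almost every $x$. By \ref{H1}, \ref{H2} and the full support of $\rho$, it holds for every $x$. So for $h'>h$ and every $x$ we have $\PP_x[G]\to1$ as $n_0\to\infty$. Letting $h'$ decrease to $h$ gives the upper bounds in Theorem~\ref{thm:dim}.

\subsection{Lower Bound}
The argument is related to the Ledrappier--Young formula and to the local entropy averages of \cite{HS12}. Let $\chi^{(1)}<\dots<\chi^{(p)}$ be the distinct values of the $\chi_i$. Let $\pi_j$ be the quotient map by the generalised eigenspaces with exponents larger than $\chi^{(j)}$, and let $A_j$ be the induced matrix. Put $h_j=\min\{h,-\log|\det A_j|\}$. With the convention $1/\chi^{(p+1)}=0$, summation by parts gives
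\begin{equation}\label{eq:parts}
\sum_{j=1}^p\Big(\frac1{\chi^{(j)}}-\frac1{\chi^{(j+1)}}\Big)h_j=s_A(h).
\end{equation}

Fix a small $\eps>0$ and a large $L\ge1/\eps$. Let $I^j(\omega)$ be minus the logarithm of the $\PP_{x_0}$-probability that $\pi_jS_L$ lies in the same level $L$ cell as $\pi_jS_L(\omega)$. Write $I_i^j=I^j\circ\sigma^{iL}$. This variable is bounded and is determined by $x_{(i+1)L}$. By Theorem~\ref{thm:entropy} for the quotient systems and by \ref{E1}, we can choose $L$ so that always
\[
\E[I_i^j\mid x_{iL}]\ge L(h_j-\eps).
\]
Let $G'$ be the set of histories with
\[
\Big|\sum_{i<n}\big(I_i^j-\E[I_i^j\mid x_{iL}]\big)\Big|\le\eps n\quad\text{for all $j$ and all }n\ge n_0.
\]
By the strong law for bounded martingale differences, $\PP_x[G']\to1$ as $n_0\to\infty$ for every $x$.

Let $y\in\R^d$ and let $r$ be small. Set $n_j=\lfloor(1-\eps)\log r^{-1}/(L\chi^{(j)})\rfloor$ and $n_{p+1}=0$. For $0\le i<n_1$ define $j(i)$ by $n_{j(i)+1}\le i<n_{j(i)}$. On $G'$ we have, by \eqref{eq:parts},
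\begin{equation}\label{eq:infosum}
\sum_{i<n_1}I_i^{j(i)}\ge(s_A(h)-O(\eps))\log r^{-1}.
\end{equation}
For $j=j(i)$ and small $r$ we also have $r\|A_j^{-(i+1)L}\|\le1$. If $S\in B(y,r)$, then
\[
\pi_jS_L(\sigma^{iL}\omega)\in A_j^{-iL}\pi_j(y-S_{iL}(\omega))+A_j^LB(0,O(1)).
\]
Call this event $E_i$. It is determined by $x_{(i+1)L}$. The set on the right is determined by $x_{iL}$ and meets at most $C=O(1)$ cells of level $L$. By the definition of $I^j$, each of these cells contributes at most one to $\E[\exp(I_i^{j(i)})1_{E_i}\mid x_{iL}]$, so this expectation is at most $C$. Iterating,
\[
\E_x\Big[\exp\Big(\sum_{i<n_1}I_i^{j(i)}\Big)1_{\{S\in B(y,r)\}}\Big]\le C^{n_1}\le r^{-O(\eps)}.
\]
Combined with \eqref{eq:infosum}, this gives
\[
\PP_x[G'\cap\{S\in B(y,r)\}]\le r^{s_A(h)-O(\eps)}
\]
for all $x$, all $y$ and all sufficiently small $r$. Integrating over an $r$-ball of $M$ with respect to $m$ gains a factor $O_m(r^{\dim M})$. Now apply the mass distribution principle, and let $n_0\to\infty$ and then $\eps\to0$. This gives the lower bounds in Theorem~\ref{thm:dim}. \qed

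\section{Non-Degeneracy}\label{sec:nondeg}

The slopes satisfy the recursion
\begin{equation}\label{eq:sloperec}
DS(\omega)\,DT(x_1)=D\phi(x_1)+A\,DS(\sigma\omega).
\end{equation}
For an eigencovector $\ell$, let $X_\ell$ be the set of $x$ at which Definition~\ref{def:nondeg} fails for $\ell$ and some unit vector $u$. This set is closed, and $T^{-1}X_\ell\subset X_\ell$ by \eqref{eq:sloperec}. As preimages are dense, $X_\ell$ is either empty or all of $M$.

\begin{lemma}\label{lem:generic}
For $r\ge1$, the non-degenerate $\phi$ contain an open and dense subset of $C^r(M,\R^d)$.
\end{lemma}

\begin{proof}
Fix a non-periodic point $x$ and let $\mathcal H=\mathrm{Hom}(T_xM,\R^d)$ and $p=\dim\mathcal H$. Choose $n$ and histories $\omega^0,\dots,\omega^p$ of $x$ with distinct points $x_n^i$. Since $x$ is not periodic, these points occur nowhere else in the chosen histories. Consider the continuous linear map
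\[
\phi\mapsto\big(DS(\omega^i)-DS(\omega^0)\big)_{1\le i\le p}\in\mathcal H^p.
\]
Take smooth $\phi$ with prescribed derivatives at the points $x_n^i$, with uniformly bounded derivative, and with support shrinking to these points. All other terms of the series then tend to zero. So the map has dense image and is therefore onto. It follows that its components form a basis of $\mathcal H$ for an open and dense set of $\phi$. For such $\phi$ the point $x$ lies in no $X_\ell$, so every $X_\ell$ is empty.
\end{proof}

\begin{lemma}\label{lem:circle}
Let $M=\R/\Z$ and let $\ell$ be an eigencovector. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $X_\ell\ne\emptyset$;
\item equation \eqref{eq:cobound} has a continuous solution $f$;
\item $\ell S(\omega)$ depends only on $x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (i) holds, then $X_\ell=M$, so $\ell DS(\omega)=f_1(x_0)$ for a continuous $f_1$. By \eqref{eq:sloperec}, $(f_1\circ T)T'=\ell\phi'+\zeta f_1$. Integrating gives $(\pm\deg T-\zeta)\int f_1=0$, so $f_1$ has a periodic primitive $f$. Then $f\circ T-\zeta f-\ell\phi$ is constant. As $\zeta\ne1$, adding a constant to $f$ gives (ii). Under (ii) the series telescopes to $\ell S(\omega)=f(x_0)$, which is (iii). Finally (iii) implies (i) by \eqref{eq:Lip}.
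\end{proof}

\section{Absolute Continuity}\label{sec:AC}

We now prove Theorem~\ref{thm:AC}. If $\phi$ is degenerate, then by Lemma~\ref{lem:circle} the measure $\mu$ is carried by a set $\{\ell y=f(x)\}$, which has zero volume. From now on let $\phi$ be non-degenerate and $C^2$, and let $\log b>\chi$.

We take $g=1/b$ and identify $M$ with $[0,1)$. Under $\PP$ the point $x=x_0$ is uniform and $x_n=(x_{n-1}+a_n)/b$, where the digits $a_n\in\{0,\dots,b-1\}$ are uniform and independent of $x$ and of each other. The point $z=(x,S)$ has law $\mu$, and $z=F(z\circ\sigma)$. For fixed digits, the derivative of $S$ in $x$ is
\[
S'=\sum_{n\ge1}b^{-n}A^{n-1}\phi'(x_n).
\]

\subsection{Positions and Slopes}
The next two lemmas are instances of the relation between entropy growth and conditional entropy in \cite{FH09}.

\begin{lemma}\label{lem:position}
We have $H(a_1\mid z)>0$.
\end{lemma}

\begin{proof}
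Otherwise $a_1$ is a Borel function of $z$. Given $\eps\in(0,1/2)$, there are then disjoint compact sets $Z_0,\dots,Z_{b-1}$ with $\PP[z\in Z_{a_1}]>1-\eps$. Choose $k$ such that for $j\ge k$ the cells of $\cD_j$ have diameter less than the distances between these sets. For $i<n$, the data $x$, $a_1,\dots,a_i$ and $\cD_{n+k}(S)$ determine $x_i$ and confine $S\circ\sigma^i$ to a translate of a cell of $\cD_{n+k-i}$. So they allow us to guess $a_{i+1}$ with probability at least $1-\eps$. By Fano's inequality and \ref{E2},
\[
n\log b=H(a_1,\dots,a_n\mid x)\le(n+k)\chi+O(1)+n\eps',
\]
where $\eps'\to0$ as $\eps\to0$. This contradicts $\log b>\chi$.
\end{proof}

\begin{lemma}\label{lem:slope}
For every eigencovector $\ell$ we have $H(a_1\mid x,\ell S')=0$.
\end{lemma}

\begin{proof}
If the eigenvalue $\zeta$ is real, we may replace $\ell$ by its real or imaginary part and so assume that $\ell$ is real. The function $\tilde S=\ell S'$ is the function $S$ of another system of our type. Its fibre is $\R$ or $\C$ according as $\zeta$ is real or not, its matrix $\tilde A$ is multiplication by $\zeta/b$, and its forcing term is the $C^1$ function $\ell\phi'/b$. Its eigencovectors are the multiples of $y\mapsto y$ and $y\mapsto\bar y$. If it were degenerate, then by Lemma~\ref{lem:circle} the slope $\ell S'$ would depend only on $x$, contrary to the non-degeneracy of $\phi$.

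Since $|\det\tilde A|<1/b$, Theorem~\ref{thm:entropy} gives $\tilde H_n(\tilde S\mid x)=n\log b-o(n)$, where $\tilde H_n$ refers to the partitions of the new system. Given $x$ and $a_1,\dots,a_i$, the variables $\tilde S$ and $\tilde S\circ\sigma^i$ determine each other. The chain rule and the invariance of $\PP$ thus give the equality in
\[
nH(a_1\mid x,\tilde S)=H(a_1,\dots,a_n\mid x,\tilde S)\le n\log b-\tilde H_n(\tilde S\mid x)+O(1)=o(n).
\]
The inequality holds because $x,a_1,\dots,a_n$ confine $\tilde S$ to $O(1)$ cells of level $n$.
\end{proof}

\subsection{The Slopes Span}
Let $W(z)$ be the range of the conditional covariance matrix of $S'$ given $z$. It is the smallest subspace having a translate that carries the conditional law of $S'$.

\begin{proposition}\label{prop:span}
For $\mu$-almost every $z$ we have $W(z)=\R^d$.
\end{proposition}

\begin{proof}
We have $bS'=\phi'(x_1)+AS'\circ\sigma$, and $z\circ\sigma$ determines both $x_1$ and $z$. Hence $AW(z)\subset W(Fz)$ for $\mu$-almost every $z$. The system $(F,\mu)$ is mixing by \ref{H3}. So $\dim W$ is almost everywhere equal to a constant $j$, and $AW(z)=W(Fz)$.

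We claim that $W$ is almost everywhere constant. We may assume $j\ge1$, and we view $W(z)$ as a point of the projective space of $\wedge^j\R^d$, on which $B=\wedge^jA$ acts. By Poincar\'e recurrence, $W(z)$ is almost surely a recurrent point of $B$. For $t>0$ let $E_t$ be the real subspace whose complexification is spanned by the eigenvectors of $B$ with eigenvalues of modulus $t$. The Jordan form shows that every accumulation point of a forward orbit of $B$ is a line in some $E_t$. On $E_t$ the map $B/t$ preserves an inner product. So the union of the projective spaces of the $E_t$ carries a $B$-invariant metric. The distance between $W(z)$ and $W(z')$ is invariant under the ergodic map $F\times F$, and is therefore constant almost everywhere. It is arbitrarily small with positive probability, so it vanishes. This proves the claim.

Thus $W$ is a fixed $A$-invariant subspace. If it is proper, some eigencovector $\ell$ vanishes on it. Then $\ell S'$ is almost surely a function of $z$, and $H(a_1\mid z)\le H(a_1\mid x,\ell S')$. This contradicts Lemmas~\ref{lem:position} and~\ref{lem:slope}.
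\end{proof}

\subsection{Conclusion of Proof of Theorem~\ref{thm:AC}}
We use the following result.

\begin{theorem}[{\cite[Corollary 1.12]{DPR16}}]\label{thm:DPR}
Let $\mathbf T_1,\dots,\mathbf T_m$ be finite $\R^m$-valued measures on $\R^m$ whose distributional divergences are finite measures. Let $\lambda$ be a finite positive measure that is absolutely continuous with respect to each $|\mathbf T_i|$. Suppose that the vectors $d\mathbf T_i/d|\mathbf T_i|$ span $\R^m$ at $\lambda$-almost every point. Then $\lambda$ is absolutely continuous with respect to Lebesgue measure.
\end{theorem}

For a cylinder $E$ of digit sequences, put
\[
t_E(z)=\E[1_E\cdot(1,S')\mid z]\in\R^{1+d}\quad\text{and}\quad\mathbf T_E=t_E\,\mu.
\]
For a smooth compactly supported $f$ on $\R^{1+d}$,
\[
\int\nabla f\cdot d\mathbf T_E=\E\Big[1_E\int_0^1\frac{d}{dx}f(x,S(x,a))\,dx\Big],
\]
where $a=(a_n)$ is the digit sequence. This is at most $2\|f\|_\infty$ in absolute value, so the divergence of $\mathbf T_E$ is a finite measure.

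For almost every $z$ the vectors $t_E(z)$ span $\R^{1+d}$. Indeed, a linear functional that vanishes on all of them vanishes on $(1,S')$ almost surely given $z$, since $z$ determines $x$ and the cylinders generate the $\sigma$-algebra of the digits. By Proposition~\ref{prop:span} such a functional is zero.

Up to a $\mu$-null set, the space is therefore covered by countably many Borel sets $Z$, on each of which some fixed $t_{E_0},\dots,t_{E_d}$ are linearly independent. Theorem~\ref{thm:DPR} applies to $\lambda=\mu|_Z$ and $\mathbf T_{E_0},\dots,\mathbf T_{E_d}$. Hence $\mu$ is absolutely continuous. \qed

\section{Construction of Examples}\label{sec:examples}

\subsection{Expanding Maps of the Circle}

\begin{proof}[Proof of Corollary~\ref{cor:circle}]
As $F$ maps $\{x\}\times\Lambda_x$ into $\{Tx\}\times\Lambda_{Tx}$, we have $AU=U$. The class of $S(\omega)$ modulo $U$ depends only on $x_0$, and it is a $C^1$ function of $x_0$ by \eqref{eq:Lip}. Lift this function to a $C^1$ map $f:M\to\R^d$. The diffeomorphism $(x,y)\mapsto(x,y-f(x))$ conjugates $F$ to the system with forcing term $\tilde\phi=\phi+Af-f\circ T$, for which $\tilde S=S-f(x_0)\in U$. So $\tilde\phi(x_1)=\tilde S-A\tilde S\circ\sigma$ also lies in $U$, and we may take $U$ as the fibre.

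If $U=\{0\}$, then $\mu$ is carried by a $C^1$ graph and has dimension one. Otherwise, no eigencovector of $A|_U$ vanishes on all the sets $\Lambda_x-\Lambda_x$. By Lemma~\ref{lem:circle} the new system is non-degenerate, and Theorem~\ref{thm:KY} applies.
\end{proof}

\subsection{Smale--Williams Solenoids and Linear Filters}

\begin{proof}[Proof of Corollary~\ref{cor:filter}]
The kernel of an eigencovector $\ell$ is a proper $A$-invariant subspace. So $\ell\phi=c_+e^{2\pi ix}+c_-e^{-2\pi ix}$ with $(c_+,c_-)\ne(0,0)$. Suppose that $f$ solves \eqref{eq:cobound}. Comparing Fourier coefficients gives $-\zeta\hat f(\pm1)=c_\pm$ and $\hat f(\pm b^n)=\zeta\hat f(\pm b^{n+1})$. Hence $\hat f(\pm b^n)=-\zeta^{-n-1}c_\pm$, which is unbounded for one of the signs. This is impossible, so $\phi$ is non-degenerate by Lemma~\ref{lem:circle}. The corollary now follows from Theorems~\ref{thm:KY}, \ref{thm:attractor} and~\ref{thm:AC}.
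\end{proof}

\end{document}
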